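\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\cO{\mathcal{O}}
\def\RR{\mathcal{R}}
\def\LL{\mathcal{L}}
\def\cS{\mathcal{S}}
\def\cA{\mathcal{A}}
\def\UU{\mathcal{U}}
\def\YY{\mathcal{Y}}
\def\GG{\mathbb{G}}
\def\PP{\mathbb{P}}
\def\ZZ{\mathbb{Z}}
\def\FF{\mathbb{F}}
\def\TT{\mathbb{T}}
\def\De{\Delta}
\def\Db{\bar{\Delta}}
\def\vt{\vartheta}
\def\lra{\longrightarrow}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}

\title{The Schottky problem for ordinary abelian varieties
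in characteristic $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

Let $(A,\Theta)$ be a principally polarized abelian variety of
dimension $g$ over an algebraically closed field $k$. The Schottky
problem asks how to decide, from the theta constants of $A$, whether
$A$ is the Jacobian of a curve. Its weak form asks for equations in
the theta constants whose zero set has the Jacobian locus as an
irreducible component.

\bigskip

Over the complex numbers there are two main lines of work. Van Geemen
\cite{vg} and Donagi \cite{don} proved that the Schottky--Jung
relations solve the weak problem, and Farkas, Grushevsky and Salvati
Manni \cite{fgs} extracted from them explicit equations in every
genus. The criteria of Gunning \cite{gun}, Welters \cite{wel} and
Arbarello--De Concini \cite{adc} led to Shiota's characterization of
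Jacobians by the KP equation \cite{shi} and to Krichever's
characterization by trisecants \cite{kri}. In Dubrovin's form
\cite{dub}, the KP equation is a condition on the theta constants and
their derivatives up to order four. The algebro-geometric proof of
Shiota's theorem proposed in \cite{acp} was recently completed by
Huang and Jiang \cite{hj}.

\bigskip

Andreatta \cite{and} extended van Geemen's theorem to every
characteristic other than $2$. In characteristic $2$ both approaches
break down at the first step. The classical theta constants with
half-integer characteristics degenerate, and the bilinear KP equation,
which is divisible by $24$, reduces to $0=0$. Moreover, the
construction of wave functions requires repeated integration along a
vector field. We know of no equations in theta constants for the
Jacobian locus in this characteristic.

\bigskip

In this paper we solve both forms of the problem for ordinary abelian
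varieties in characteristic $2$. Such a variety has one theta constant
$\vt_u$ for each $u \in A[4](k) \cong (\ZZ/4\ZZ)^g$; these constants
appear in the work of Laszlo and Pauly \cite{lp}. We show (Theorem
\ref{criterion}) that $A$ is the Jacobian of a smooth curve if and
only if there is an injective homomorphism
$$ A[4](k) \lra (k[t]/t^4)^\times, \qquad
u \longmapsto 1 + a_u t + b_u t^2 + c_u t^3, $$
such that, for every point $\sigma$ of order $2$,
$$ \sum_{\{\pm u\},\ 2u = \sigma} \vt_u^2 \, (b_u^2 + a_u c_u) = 0 . $$
No derivative of a theta function occurs, and no hypothesis is made on
the singularities or the irreducibility of $\Theta$. The difficulty
with integration disappears because a general invariant vector field
acts on $H^0(A,\cO(2\Theta))$ with distinct eigenvalues.

\bigskip

Eliminating $b$ and $c$, we obtain closed formulae for the quadrics
through a general canonical curve (section \ref{secquad}). They make
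sense for abelian varieties which are not Jacobians, and for
$g \geq 5$ the condition that these quadrics span a space of dimension
at most $\binom{g-2}{2}$ gives explicit determinantal equations
solving the weak problem (Theorem \ref{weak}). We do not know whether
these equations have other components, and we do not treat
non-ordinary abelian varieties.

\section{Review of theta constants in characteristic $2$}

Throughout, $k$ is algebraically closed of characteristic $2$ and
$(A,\Theta)$ is an ordinary principally polarized abelian variety of
dimension $g \geq 2$, with $\Theta$ symmetric. We put
$M = \cO(\Theta)$, $G = A[2](k)$ and $G_2 = A[4](k)$, and we write
$L(n\Theta) \subset k(A)$ for the space of functions with poles
bounded by $n\Theta$.

We use the following standard facts (see \cite{mum}). The divisor
$\Theta$ is reduced, $L(\Theta) = k$, and $|2\Theta|$ has no base
points. If $\theta$ is a local equation of $\Theta$, then
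\begin{equation} \label{normal}
\Lie A \lra H^0(\Theta, M|_\Theta), \qquad
\partial \longmapsto \partial\theta|_\Theta
\end{equation}
is an isomorphism.

\subsection{Theta bases and jets}

By the theorem of the square, and because $k^*$ is uniquely
$2$-divisible, there are unique families of rational functions
$(x_\sigma)_{\sigma \in G}$ and $(z_u)_{u \in G_2}$ such that
\begin{align*}
\dv x_\sigma &= 2(T_\sigma^*\Theta - \Theta), &
x_{\sigma+\sigma'} &= x_\sigma \cdot T_\sigma^* x_{\sigma'}, \\
\dv z_u &= 4(T_u^*\Theta - \Theta), &
z_{u+v} &= z_u \cdot T_u^* z_v .
\end{align*}
Here $T$ denotes translation. Uniqueness gives $z_\sigma = x_\sigma^2$,
$[-1]^*x_\sigma = x_\sigma$ and $[-1]^*z_u = z_{-u}$. These are the
Theta bases of \cite{lp} section 2.3, divided by their elements of
index $0$.

An {\em $n$-jet} is a point $\gamma \in A(k[t]/t^{n+1})$ which reduces
to the origin. Translation by $\pm\gamma$ defines commuting invariant
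differential operators
$$ T_\gamma^* = 1 + Dt + \De t^2 + \cdots, \qquad
T_{-\gamma}^* = 1 + Dt + \Db t^2 + \cdots, $$
where $D$ is a vector field, $\Db = \De + D^2$, and
$\De(ff') = f\De f' + Df\,Df' + f'\De f$. From the identity
$h + h^{-1} = (1+h)^2h^{-1}$ we get
\begin{equation} \label{evenpart}
T_\gamma^* + T_{-\gamma}^* \equiv
D^2t^2 + D^3t^3 + (D^4 + \De\Db)\,t^4 \pmod{t^5}.
\end{equation}
If $n \leq 3$, then $T_\gamma^*$ fixes fourth powers. Therefore
$\chi_\gamma(u) = T_\gamma^*z_u/z_u$ has neither zeros nor poles, and
lies in $(k[t]/t^{n+1})^\times$. It is multiplicative in $u$ and in
$\gamma$.

\begin{lem} \label{basis}
\begin{itemize}
\item[(i)] There is an isomorphism $\Hom(G,k) \to \Lie A$,
$a \mapsto D_a$, such that $D_ax_\sigma = a(\sigma)x_\sigma$. We have
$D_a^2 = D_{a^2}$ and $D_az_u = a(2u)z_u$, and the $x_\sigma$ form a
basis of $L(2\Theta)$.
\item[(ii)] For $n \leq 3$, the map $\gamma \mapsto \chi_\gamma$ is a
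bijection from the set of $n$-jets to
$\Hom(G_2,(k[t]/t^{n+1})^\times)$.
\item[(iii)] Exactly one of the symmetric theta divisors
$T_\sigma^*\Theta$ does not contain the origin.
\end{itemize}
\end{lem}

\begin{proof}
(i) The form $dx_\sigma/x_\sigma$ is regular, hence invariant, and it
is additive in $\sigma$. If it vanishes, then $x_\sigma$ is a square,
so $T_\sigma^*\Theta \sim \Theta$ and $\sigma = 0$. Logarithmic forms
are fixed by the Cartier operator, so their independence over $\FF_2$
implies their independence over $k$. This gives the isomorphism and
the formula for $D_a^2$. Since
$2T_u^*\Theta \sim T_{2u}^*\Theta + \Theta$, the function $z_u/x_{2u}$
is a square, which gives the formula for $D_az_u$. The $2^g$ functions
$x_\sigma$ are eigenvectors for distinct characters, so they form a
basis.

(ii) Every $(n-1)$-jet extends to an $n$-jet. On the kernels of
reduction modulo $t^n$ our map is the isomorphism
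$\Lie A \to \Hom(G_2,k)$ given by (i). The claim follows by induction
on $n$.

(iii) The divisors $2T_\sigma^*\Theta$ span $|2\Theta|$, so we may
assume that $0 \notin \Theta$. As $x_\sigma$ is even,
\eqref{evenpart} gives $a(\sigma)^2x_\sigma(0) = 0$ for all $a$. Hence
$x_\sigma(0) = 0$ for $\sigma \neq 0$.
\end{proof}

From now on $\Theta$ is the symmetric theta divisor which misses the
origin. For $\sigma \in G$ non-zero, $S_\sigma$ denotes a set of
representatives of $\{u \in G_2 : 2u = \sigma\}$ modulo $\pm 1$.

\begin{definition}
The theta constants of $A$ are the elements $\vt_u = z_u(0) \in k$,
for $u \in G_2$. For $\sigma \neq 0$ we put
$\lambda_\sigma = \sum_{u \in S_\sigma} \vt_u$.
\end{definition}

Note that $\vt_{-u} = \vt_u$.

\subsection{Two consequences of the addition formula}

Let $\mathrm{add}, \mathrm{sub}: A \times A \to A$ be the sum and the
difference. The addition formula of \cite{lp} section 2.4, proved
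there by Sekiguchi's method, says that the function
$\Phi(y,y') = \sum_{\sigma \in G} x_\sigma(y)x_\sigma(y')$ satisfies
\begin{equation} \label{addition}
\dv \Phi = \mathrm{add}^*\Theta + \mathrm{sub}^*\Theta
- 2p_1^*\Theta - 2p_2^*\Theta .
\end{equation}

\begin{lem} \label{roots}
If a section of $M^2|_\Theta$ is a square at every generic point of
$\Theta$, then it is equal to $(D_w\theta)^2$ for some
$w \in \Hom(G,k)$.
\end{lem}

\begin{proof}
Let $x \in \Theta$ be a closed point, and let
$\mathfrak{m}_x^{[2]} \subset \cO_{A,x}$ be the ideal generated by the
squares of the elements of $\mathfrak{m}_x$. Suppose that
$\theta \in \mathfrak{m}_x^{[2]}$. Choose $y$ such that $y$ and $x-y$
lie outside $\Theta$. By \eqref{addition}, the function
$\sum_\sigma x_\sigma(y)x_\sigma$ belongs to
$\mathfrak{m}_{x-y}^{[2]}$. This ideal is stable under derivations, so
it contains every eigencomponent of that function. One of them is the
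constant $1$, which is absurd.

By Fedder's criterion \cite{fed}, the condition
$\theta \notin \mathfrak{m}_x^{[2]}$ means that $\cO_{\Theta,x}$ is
Frobenius split: it has an additive endomorphism $\phi$ with
$\phi(1) = 1$ and $\phi(h^2f) = h\phi(f)$. If $f \in \cO_{\Theta,x}$
and $h^2f = h'^2$, with $h$ not a zero divisor, then $h\phi(f) = h'$.
So the square root $h'/h$ of $f$ is regular. Square roots on the
reduced scheme $\Theta$ are unique, hence they glue to a section of
$M|_\Theta$, and we apply \eqref{normal}.
\end{proof}

\begin{lem} \label{expansion}
There are constants $\epsilon_\sigma \in k^*$, for $\sigma \neq 0$,
with the following property. Let $\gamma$ be a $4$-jet whose $2$-jet
corresponds to $u \mapsto 1 + a(2u)t + b(u)t^2$. Then
$$ x_\sigma(\gamma) = \epsilon_\sigma \left(
\lambda_\sigma^2a(\sigma)^2t^2 + \lambda_\sigma^2a(\sigma)^3t^3
+ E_\sigma t^4 \right), $$
where
$$ E_\sigma = \sum_{u \in S_\sigma} \vt_u^2
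\left( b(u)^2 + a(\sigma)^2b(u) + a(\sigma)^4 \right). $$
\end{lem}

\begin{proof}
Fix $v$ with $2v = \sigma$. We have
$$ z_v(y)z_v(y')\,\Phi(y+v,y'+v)^2 = \sum_{2u = \sigma} z_u(y)z_u(y'), $$
and by \eqref{addition} the divisor of this function is
$2\,\mathrm{add}^*T_\sigma^*\Theta + 2\,\mathrm{sub}^*\Theta
- 4p_1^*\Theta - 4p_2^*\Theta$. Its restriction to $y' = 0$ therefore
has the same divisor as $x_\sigma$, so that
$$ x_\sigma = \epsilon_\sigma \sum_{u \in S_\sigma} \vt_u(z_u + z_{-u})
$$
for some $\epsilon_\sigma \in k^*$. Now
$z_{-u}(\gamma) = z_u(-\gamma)$, $Dz_u = a(\sigma)z_u$ and
$\De z_u = b(u)z_u$. The formula follows from \eqref{evenpart}.
\end{proof}

\section{The KP equation in characteristic $2$} \label{seckp}

In this section we fix a $2$-jet, with operators $D = D_a$, $\De$,
$\Db$ and homomorphism $u \mapsto 1 + a(2u)t + b(u)t^2$. We assume
that {\em $a: G \to k$ is injective}. By the non-vanishing of the
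Moore determinant,
\begin{equation} \label{moore}
D,\ D^2,\ D^4,\ \ldots,\ D^{2^{g-1}} \quad
\text{is a basis of } \Lie A.
\end{equation}
A prime divisor to which $D$ is tangent would thus be tangent to every
vector field, which is impossible at a smooth point. Hence the
equations $\theta = D\theta = 0$ define a Cartier divisor $\Sigma$ on
$\Theta$.

\subsection{Bilinear expressions}

Let $\pi: \tilde{A} \to A$ be the third iterate of the Verschiebung.
It is \'etale, and $\pi^*M$ is an eighth power. We can therefore
choose local equations $\theta$ of $\pi^*\Theta$ which differ by eighth
powers of units. All local computations are made on $\tilde{A}$ with
these equations. The operators attached to a $4$-jet commute with
multiplication by eighth powers, so a bilinear expression in the
derivatives of $\theta$, divided by $\theta^2$, is a well-defined
rational function. We write $\theta_i = D^i\theta$ and put
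$$ \wp_w = \frac{\theta\,D_w^2\theta + (D_w\theta)^2}{\theta^2},
\qquad
P = \theta\,(D^4 + \De\Db)\theta + \theta_1\theta_3
+ \De\theta\,\Db\theta . $$

For a $4$-jet $\gamma$, formula \eqref{addition} gives
$$ \frac{T_\gamma^*\theta \cdot T_{-\gamma}^*\theta}{\theta^2}
= \kappa(t) \sum_{\sigma \in G} x_\sigma(\gamma)x_\sigma $$
with a constant $\kappa(t) = 1 + \kappa_1t + \cdots + \kappa_4t^4$,
because both sides have the same divisor. The coefficient of $t$ shows
that $\kappa_1 = 0$. We compare the coefficients of $t^2$, for a jet
in the direction $w$, and those of $t^4$, for a jet extending the given
one. By Lemma \ref{expansion} we obtain, up to additive constants,
\begin{equation} \label{wpP}
\wp_w = \sum_{\sigma \neq 0}
\epsilon_\sigma\lambda_\sigma^2w(\sigma)^2x_\sigma, \qquad
\frac{P}{\theta^2} = \sum_{\sigma \neq 0} \epsilon_\sigma
\left( E_\sigma + \kappa_2\lambda_\sigma^2a(\sigma)^2 \right) x_\sigma .
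\end{equation}
In particular these functions descend to $A$. Since $k$ is perfect,
\begin{equation} \label{defR}
\RR := k + \{D\wp_w\}_w = k + \Big\{ \sum_{\sigma \neq 0}
\epsilon_\sigma\lambda_\sigma^2a(\sigma)w(\sigma)x_\sigma \ : \
w \in \Hom(G,k) \Big\}
\end{equation}
is a subspace of $L(2\Theta)$ of dimension at most $g+1$.

\subsection{Integration along $D$}

Condition (3) below says that $f$ has no residue along $\Theta$ in the
direction $D$.

\begin{prop} \label{integration}
For $f = R/\theta^2 \in L(2\Theta)$ the following are equivalent.
\begin{enumerate}
\item $f \in \RR$.
\item $R \in (\theta,\theta_1)$.
\item $D(\theta_1R) \equiv 0 \pmod{\theta}$.
\end{enumerate}
\end{prop}

\begin{proof}
We have $\theta^2D\wp_w = \theta_1\varphi + \theta D\varphi$ with
$\varphi = D_w^2\theta$. This shows that (1) implies (2) and (3).

Assume (2). Then $R|_\Theta$ is the product of $\theta_1$ and a section
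of $M|_\Theta$, which by \eqref{normal} is of the form $D_w^2\theta$.
Hence $f + D\wp_w \in L(\Theta) = k$, which is (1).

Assume (3). Since $a(\sigma) \neq 0$ for $\sigma \neq 0$, Lemma
\ref{basis} gives $f' = R'/\theta^2 \in L(2\Theta)$ such that
$f + Df'$ is constant. Let $\cO$ be the local ring of $\tilde{A}$ at a
generic point of $\pi^*\Theta$, and put $\tau = R/\theta_1 \in \cO$.
By (3), $D\tau \in \theta\cO$, so
$$ f + D(\tau/\theta) = D\tau/\theta \in \cO . $$
Thus $D(f' + \tau/\theta) \in \cO$. By \eqref{moore} it follows that
$\partial(f' + \tau/\theta) \in \cO$ for {\em every}
$\partial \in \Lie A$, that is
$\partial(R' + \theta\tau) \in \theta^2\cO$. So the class of $R'$ in
the field $\cO/\theta$ has differential zero and is a square. As $\pi$
is \'etale, the section of $M^2|_\Theta$ defined by $f'$ is a square at
every generic point. By Lemma \ref{roots} it equals $(D_w\theta)^2$
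for some $w$. Then $f' + \wp_w \in L(\Theta) = k$, and $f \in \RR$.
\end{proof}

\begin{cor} \label{kp}
The following conditions on the $2$-jet are equivalent.
\begin{enumerate}
\item It extends to a homomorphism
$\chi(u) = 1 + a(2u)t + b(u)t^2 + c(u)t^3$ from $G_2$ to
$(k[t]/t^4)^\times$ such that
\begin{equation} \label{main}
\sum_{u \in S_\sigma} \vt_u^2\left( b(u)^2 + a(\sigma)c(u) \right) = 0
\qquad \text{for all } \sigma \in G,\ \sigma \neq 0 .
\end{equation}
\item $\De\theta\,\Db\theta \in (\theta,\theta_1)$.
\item The expression
$\Pi = \theta_1^2\,\De\Db\theta + D(\theta_1\,\De\theta\,\Db\theta)$
is divisible by $\theta$.
\end{enumerate}
\end{cor}

\begin{proof}
The coefficient of $t^2$ in the logarithmic derivative of $\chi(u)$ is
additive in $u$. Hence the extensions of the $2$-jet are given by
\begin{equation} \label{formulac}
c(u) = a(2u)b(u) + a(2u)^3 + w(2u), \qquad w \in \Hom(G,k),
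\end{equation}
and \eqref{main} reads $E_\sigma = \lambda_\sigma^2a(\sigma)w(\sigma)$.
By \eqref{wpP} and \eqref{defR}, condition (1) therefore means that
$P/\theta^2 \in \RR$. We have
$P \equiv \De\theta\,\Db\theta$ modulo $(\theta,\theta_1)$ and
$D(\theta_1P) \equiv \Pi$ modulo $\theta$, so Proposition
\ref{integration} applies.
\end{proof}

\subsection{Propagation of residues}

The next lemma is an integral form of the computation by which
Krichever shows, over $\mathbb{C}$, that the residues of a wave
function vanish to all orders (see \cite{akm}, \cite{kri}).

\begin{lem} \label{identity}
Let $\tau$ be a local function on $\tilde{A}$, let $s$ and $\mu$ be
scalars, and put
$$ B = \theta\,\De\tau + \theta_1D\tau + \Db\theta\cdot\tau
+ s(\theta D\tau + \theta_1\tau) + \mu\,\theta\tau . $$
Then, modulo $\theta$,
$$ \theta_1^2\,\De B + \theta_1\theta_2\,DB
+ (\theta_1\theta_3 + \theta_2\De\theta + \mu\theta_1^2)B
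+ s\,\theta_1D(\theta_1B) \equiv \Pi\,\tau . $$
\end{lem}

\begin{proof}
Suppose first that $s = 0$. The Leibniz rules give, modulo $\theta$,
\begin{align*}
B &\equiv \theta_1D\tau + \Db\theta\cdot\tau, \\
DB &\equiv \theta_1\Db\tau + \De\theta\cdot D\tau
+ (D\Db\theta + \mu\theta_1)\tau, \\
\De B &\equiv \theta_2\Db\tau + (\theta_3 + \mu\theta_1)D\tau
+ (\De\Db\theta + \mu\De\theta)\tau .
\end{align*}
In the stated combination the terms in $\Db\tau$ and in $D\tau$
cancel. Since $\theta_2 = \De\theta + \Db\theta$, the coefficient of
$\tau$ is $\Pi$.

The general case follows on replacing $\De$ and $\Db$ by $\De + sD$
and $\Db + sD$, which satisfy the same rules. This adds
$s\theta_1^2\theta_3 + s^2\theta_1^2\theta_2$ to each of the two terms
of $\Pi$, so $\Pi$ does not change.
\end{proof}

\section{Characterization of ordinary Jacobians}

A homomorphism $\chi$ as in Corollary \ref{kp} satisfies
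$\chi(2u) = 1 + a(2u)^2t^2$. Hence $\chi$ is injective if and only if
$a$ is.

\begin{thm} \label{criterion}
Let $(A,\Theta)$ be an ordinary principally polarized abelian variety
of dimension $g \geq 2$ in characteristic $2$.
\begin{enumerate}
\item $(A,\Theta)$ is the Jacobian of a smooth curve if and only if
there is an injective homomorphism
$\chi: G_2 \to (k[t]/t^4)^\times$ satisfying the $2^g-1$ equations
\eqref{main}.
\item In that case the points $[a] \in \PP(\Lie A)$ given by the
injective solutions lie on the canonical image of the curve, and fill
it up to a finite set.
\end{enumerate}
\end{thm}

The proof takes up the rest of this section.

\subsection{Jacobians satisfy the equations}

We use the infinitesimal form of Weil's decomposition. Let $A$ be the
Jacobian of a smooth curve $C$, and identify $\Theta$ with $W_{g-1}$,
so that $-1$ acts by $L \mapsto K_C \otimes L^{-1}$. For $o \in C$ let
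$\gamma$ be the $2$-jet at $o$ of the map $q \mapsto \cO(q-o)$. Its
direction $[a]$ is the canonical image of $o$. For all but finitely
many $o$, the map $a$ is injective and $h^0(2o) = 1$. We fix such a
point.

Put $Z = W_{g-2} + o \subset \Theta$. Since
$Z + \gamma \subset \Theta$, the functions $\theta$, $\theta_1$ and
$\De\theta$ vanish on $Z$. By symmetry $\theta$, $\theta_1$ and
$\Db\theta$ vanish on $-Z$. We have $Z \neq -Z$, because
$h^0(K_C - 2o - E) = 0$ for a general effective divisor $E$ of degree
$g-2$. By Poincar\'e's formula both $Z$ and $-Z$ have degree $g!/2$
with respect to $\Theta$, while $\Sigma$ is Cohen--Macaulay of degree
$g!$. Therefore $\Sigma$ is the reduced scheme $Z \cup (-Z)$, and
$\De\theta\,\Db\theta$ vanishes on it. Corollary \ref{kp} now gives a
solution of \eqref{main} with direction $[a]$.

\subsection{Construction of a curve}

Conversely, assume that \eqref{main} has an injective solution, and use
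the notation of section \ref{seckp} for its $2$-jet.

\begin{lem} \label{irreducible}
The divisor $\Theta$ is irreducible.
\end{lem}

\begin{proof}
Otherwise $(A,\Theta)$ is a product
$(A_1,\Theta_1) \times (A_2,\Theta_2)$. Near a general point of
$\Theta_1 \times \Theta_2$, the function $\theta$ is a unit times
$f_1f_2$, where $f_i$ is a local equation of $\Theta_i$. At this point
$\theta = \theta_1 = 0$, and $\De\theta\,\Db\theta$ is a unit times
$(Df_1\,Df_2)^2$. This is non-zero since $D$ is tangent to no component
of $\Theta$, which contradicts Corollary \ref{kp}(2).
\end{proof}

\begin{prop} \label{curve}
There is an irreducible curve $C \subset A$, smooth at the origin with
tangent direction $D$, such that for general $\eta \in C$ we have an
inclusion of sets
\begin{equation} \label{weil}
\Theta \cap T_\eta^*\Theta \subset \Sigma \cup T_\eta^*\Sigma .
\end{equation}
\end{prop}

\begin{proof}
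Let $F: A \to A'$ be the second iterate of the relative Frobenius.
Since $A$ is ordinary, the isogeny
$$ F^*: \Pic^0(A') \lra \Pic^0(A) \cong A $$
is \'etale. Here $N$ is sent to the point $\eta$ with
$T_\eta^*M \cong M \otimes F^*N$. Functions pulled back from $A'$ are
invariant under $2$-jets. So $D$ and $\De$ act on the rational sections
of $F^*N$, also when $N$ varies in a family.

Let $\psi$ be a generator of the line $H^0(M \otimes F^*N)$, viewed as
a rational section of $F^*N$, and put $\LL = \De + \wp_a$. With
$\tau = \theta\psi$ we have
\begin{equation} \label{bilinear}
\theta^2D\psi = \theta D\tau + \theta_1\tau, \qquad
\theta^2\LL\psi = \theta\,\De\tau + \theta_1D\tau
+ \Db\theta\cdot\tau .
\end{equation}
Thus $\psi$, $D\psi$ and $\LL\psi$ lie in $H^0(M^2 \otimes F^*N)$.
These spaces form a vector bundle over $\Pic^0(A')$, and the equation
\begin{equation} \label{flex}
\alpha\,D\psi + t\,\LL\psi + r\,\psi = 0
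\end{equation}
defines a closed subscheme $\cS$ of $\Pic^0(A') \times \PP^2$. For
$N = \cO$ we have $\psi = 1$, and $\wp_a$ is not constant. So the only
point of $\cS$ over $\cO$ is $s_0 = (\cO,(1:0:0))$. We work in the
chart $\alpha = 1$.

\bigskip

We first compute the tangent space of $\cS$ at $s_0$. Let $N$ move to
first order in the direction corresponding to $D_w \in \Lie A$. In
local trivializations coming from $A'$ we have
$\psi = 1 + \varepsilon\xi_w$, where
$\theta\xi_w \equiv D_w\theta \pmod{\theta}$. Then $D\xi_w$ is a
global function in $L(2\Theta)$, and
$$ \theta^2D\xi_w \equiv \theta_1\,D_w\theta \pmod{\theta} . $$
By Proposition \ref{integration}, the linear map
$(w,r) \mapsto D\xi_w + r$ takes its values in $\RR$. It is injective
by \eqref{normal}, hence it is an isomorphism onto $\RR$. The same
congruence shows that $\wp_a + D\xi_a$ is constant. The tangent space,
which is given by $D\xi_w + t\wp_a + r = 0$, is therefore a line, and
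on this line $w = ta$.

\bigskip

Next we show that this tangent vector is unobstructed. Let $(N,r)$ be a
$k[[t]]$-point centred at $(\cO,0)$ which satisfies \eqref{flex} modulo
$t^n$; for $n = 1$ this is no condition. Modulo $t^{n+1}$ the left
hand side of \eqref{flex} is $t^nf$, with
$f = R/\theta^2 \in L(2\Theta)$. We apply Lemma \ref{identity} over
$k((t))$, with $s = 1/t$ and $\mu = r/t \in k[[t]]$. By
\eqref{bilinear} we have $B = t^{n-1}R + O(t^n)$, and $\Pi \equiv 0$ by
Corollary \ref{kp}. The coefficient of $t^{n-2}$ in the identity of
Lemma \ref{identity} gives
$$ \theta_1D(\theta_1R) \equiv 0 \pmod{\theta} . $$
By Proposition \ref{integration}, $f \in \RR$, so $f = D\xi_w + r'$ for
some $(w,r')$. After modifying $(N,r)$ by $t^n(w,r')$, equation
\eqref{flex} holds modulo $t^{n+1}$. By induction, $\cS$ is smooth of
dimension $1$ at $s_0$, with local parameter $t$.

\bigskip

Let $V \subset \Pic^0(A')$ be the image of $\cS$, with its reduced
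structure. The projection from $\cS$ is proper and is an immersion at
$s_0$, the only point over $\cO$. So $V$ is a smooth curve near $\cO$.
We claim that $V$ is stable under $\ker F^*$. A point $N$ lies in $V$
exactly when $\psi$, $D\psi$ and $\LL\psi$ are linearly dependent. If
$F^*N_0$ has a nowhere vanishing section $e$, then $De = \beta e$ and
$\De e = \beta'e$ for some constants $\beta,\beta'$. The generator
attached to $N \otimes N_0$ is $e\psi$, and
$$ D(e\psi) = e(D\psi + \beta\psi), \qquad
\LL(e\psi) = e(\LL\psi + \beta D\psi + \beta'\psi) . $$
This proves the claim.

Consequently the image of $V$ in $A$ is also a smooth curve near the
origin, with tangent direction $D$. Let $C$ be its component through
the origin. A general $\eta \in C$ comes from a solution of
\eqref{flex} with $t \neq 0$, and $\tau$ is then a local equation of
$T_\eta^*\Theta$. By \eqref{bilinear},
$D\theta\,D\tau \in (\theta,\tau)$, which gives \eqref{weil}.
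\end{proof}

\subsection{End of the proof}

The last step is in the spirit of \cite{gun} and \cite{wel}, but we
argue with cycle classes in order to avoid questions of separability.
Let $\nu: \tilde{C} \to A$ be the normalization of $C$, and let $o$ be
the unique point over the origin. Consider the morphisms
$$ p, m: A \times \tilde{C} \lra A, \qquad
p(x,q) = x, \quad m(x,q) = x + \nu(q) . $$
By Lemma \ref{irreducible}, $p^*\Theta$ and $m^*\Theta$ are distinct
prime divisors. A component of their intersection which lies in a fibre
$A \times \{q\}$ equals $\Theta \times \{q\}$, and this forces $q = o$.
Its multiplicity is one, because $D\theta$ does not vanish identically
on $\Theta$. By \eqref{weil}, every other component is a component of
$p^{-1}\Sigma$ or of $m^{-1}\Sigma$. Hence
$$ p^*\Theta \cdot m^*\Theta = p^*Z + m^*Z' + \Theta \times \{o\} $$
for some cycles $Z$ and $Z'$ of codimension $2$ on $A$.

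We pass to $\ell$-adic cohomology, with $\ell$ odd, and let $h$ be the
class of $\Theta$. Restriction to a fibre gives $[Z] + [Z'] = h^2$. The
involution $(x,q) \mapsto (-x-\nu(q),q)$ exchanges $p$ and $-m$, and
$-1$ acts trivially on even cohomology. Adding the above relation to
its transform, we get
$$ 2\,p^*h \cdot m^*h = p^*h^2 + m^*h^2 + 2\,h \times [o] . $$
Let $\delta \in H^1(A) \otimes H^1(\tilde{C})$ be the middle K\"unneth
component of $m^*h$. Then
$$ \delta^2 = (m^*h - p^*h)^2 = -2\,h \times [o] . $$

Let $J$ be the Jacobian of $\tilde{C}$, with theta class $h_J$, and let
$f: A \to J$ be the homomorphism defined by the line bundle $m^*M$.
Then $\delta$ is the pull-back of the middle K\"unneth component
$\delta_J$ of the class of a Poincar\'e bundle. One has
$\delta_J^2 = -2\,h_J \times [o]$ (\cite{acgh} VIII.2; the formula
holds in any characteristic, since curves lift). Therefore
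$f^*h_J = h$. So $f$ embeds $(A,\Theta)$ as a principally polarized
direct factor of $J$. The theta divisor of $J$ is irreducible, hence
$f$ is an isomorphism.

Up to sign, $f$ is dual to the map $J \to A$ induced by $\nu$. So $\nu$
is, up to sign, an Abel--Jacobi embedding, and $[a]$ is the canonical
image of $o$. This proves Theorem \ref{criterion}. \qed

\section{Quadrics through the canonical curve} \label{secquad}

Let $\UU_g$ be the open subset of the moduli space $\cA_g$ which
parametrizes the ordinary $(A,\Theta)$ with $\lambda_\sigma \neq 0$ for
all $\sigma \neq 0$. For $A \in \UU_g$ choose a basis $e_1,\ldots,e_g$
of $G_2$, and use the coordinates $a_i = a(2e_i)$ on $\Lie A$. For
$u = \sum u_ie_i$, with $0 \leq u_i \leq 3$, consider the linear form
$$ \ell_u = \sum_{i \,:\, u_i \geq 2} a_i . $$
To every subgroup $W \subset G$ of order $16$ we attach the quadric
\begin{equation} \label{quadric}
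Q_W = \sum_{\sigma \in W,\ \sigma \neq 0} \frac{1}{\lambda_\sigma}
\sum_{u \in S_\sigma} \vt_u\,\ell_u\,\ell_{-u} .
\end{equation}

\begin{lem} \label{eliminate}
For every homomorphism
$\chi(u) = 1 + a(2u)t + b(u)t^2 + c(u)t^3$ we have
$$ Q_W(a)^2 = \sum_{\sigma \in W,\ \sigma \neq 0}
\frac{1}{\lambda_\sigma^2} \sum_{u \in S_\sigma}
\vt_u^2\left( b(u)^2 + a(\sigma)c(u) \right). $$
In particular $Q_W$ does not depend on the basis of $G_2$.
\end{lem}

\begin{proof}
Let $\sigma = 2u$, with coordinates $\sigma_i = u_i \bmod 2$. Expanding
$\prod \chi(e_i)^{u_i}$ gives $b(u) = \ell_u(a)^2 + \beta(\sigma)$,
where
$$ \beta(\sigma) = \sum_i \sigma_ib(e_i)
+ \sum_{i<j} \sigma_i\sigma_ja_ia_j . $$
We have $\ell_{-u}(a) = \ell_u(a) + a(\sigma)$. Together with
\eqref{formulac} this gives
$$ b(u)^2 + a(\sigma)c(u) = \left( \ell_u(a)\ell_{-u}(a) \right)^2
+ (\beta^2 + a^2\beta + a^4 + aw)(\sigma) . $$
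Since $\sigma_i^2 = \sigma_i$, the last term is a polynomial function
of degree at most $3$ on $G = \FF_2^g$, and it vanishes at $0$. The sum
of such a function over a subspace of dimension $4$ is zero.
\end{proof}

This identity is formal: it holds for arbitrary values
$\vt_u = \vt_{-u}$ with $\lambda_\sigma \neq 0$.

Let $\YY_g \subset \UU_g$ be the closed subset where the quadrics $Q_W$
span a space of dimension at most $\binom{g-2}{2}$. It is defined by
the minors of size $\binom{g-2}{2}+1$ of the matrix of their
coefficients. After clearing denominators, these minors are explicit
polynomials in the theta constants.

\begin{thm} \label{weak}
Let $g \geq 5$.
\begin{enumerate}
\item If the Jacobian of a smooth curve $C$ lies in $\UU_g$, then the
quadrics $Q_W$ contain the canonical image of $C$, and the Jacobian
lies in $\YY_g$.
\item The Jacobian of a general curve $C$ lies in $\UU_g$, and the
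$Q_W$ span the space of quadrics containing $C$.
\item The closure of the Jacobian locus in $\UU_g$ is an irreducible
component of $\YY_g$.
\end{enumerate}
\end{thm}

The first assertion of (1) follows from Theorem \ref{criterion} and
Lemma \ref{eliminate}. The second follows from Max Noether's theorem
if $C$ is not hyperelliptic, and then in general because $\YY_g$ is
closed. We prove (2) and (3) in the next section.

\section{The Jacobian locus is a component}

As in \cite{vg}, \cite{and} and \cite{fgs}, we bound the dimension near
a very degenerate point. Ours is a rational curve with $g$ nodes, which
we approach through Mumford curves as in \cite{ich}.

\subsection{Rational nodal curves}

Let $\TT$ be the torus with coordinates $q_{ij} = q_{ji}$, indexed by
the edges $e = ij$ of the complete graph on $\{1,\ldots,g\}$. We write
tangent vectors in the basis $\partial_e = q_e\,\partial/\partial q_e$
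and covectors in the dual basis. A superscript $(2)$ means that all
coordinates are squared. For a non-empty subset
$T \subset \{1,\ldots,g\}$ and a subset $S$ with four elements, put
$$ Z_T = \sum_{T = T' \sqcup T''} \ \prod_{i \in T',\, j \in T''} q_{ij},
\qquad F_S = \prod_{\emptyset \neq T \subset S} Z_T . $$
The sum runs over the unordered partitions into two parts, one of which
may be empty. Let $X \subset \TT$ be the closure of the set of points
\begin{equation} \label{cross}
q_{ij} = \frac{(p_i - r_j)(r_i - p_j)}{(p_i - p_j)(r_i - r_j)},
\end{equation}
where $p_1,r_1,\ldots,p_g,r_g \in k$ are distinct.

\begin{lem} \label{nodal}
The variety $X$ has dimension $2g-3$. Let $N$ be its conormal space at
a general point.
\begin{itemize}
\item[(i)] The elements of $N$ supported on the six edges of $S$ form a
line. A generator $v_S$ has six non-zero coordinates, and the $v_S$
span $N$.
\item[(ii)] If $g = 5$, then $N \cap N^{(2)} = 0$.
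\item[(iii)] No $Z_T$ vanishes at this point, and
$d\log F_S = h_S\,v_S^{(2)}$ with $h_S \neq 0$.
\end{itemize}
\end{lem}

\begin{proof}
Put $c_j = p_j + r_j$ and
$\varphi_j(x) = (x+p_j)^{-1} + (x+r_j)^{-1}$. The logarithmic
derivatives of \eqref{cross} with respect to $p_i$ and $r_i$ are
$\varphi_j(p_i)$ and $\varphi_j(r_i)$. So a covector $v$ kills the
image of the differential of \eqref{cross} if and only if
\begin{equation} \label{star}
\sum_{j \neq i} v_{ij}\varphi_j(p_i)
= \sum_{j \neq i} v_{ij}\varphi_j(r_i) = 0 \qquad \text{for all } i .
\end{equation}
Taking residues, we see that this is equivalent to
$\sum_{i<j} v_{ij}\varphi_i\varphi_j = 0$. The formula
$1/\varphi_j(x) = x^2/c_j + x + p_jr_j/c_j$ shows that, for fixed $i$,
the $2g-2$ coefficients in \eqref{star} are algebraically independent
functions of the parameters.

It follows that a solution of \eqref{star} with $v_{ij} = 0$ for all
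$3 \leq i < j$ is zero. So the differential has rank at least $2g-3$.
On the other hand $\dim X \leq 2g-3$, because \eqref{cross} is
invariant under $\mathrm{PGL}_2$. Hence $\dim X = 2g-3$, and $N$ is the
space of solutions of \eqref{star}, of dimension $\binom{g-2}{2}$.

(i) The first statement is the case $g = 4$ of what precedes. At each
vertex $i \in S$, the three coordinates $v_{ij}$ of $v_S$ are
proportional to the vector product of two general vectors. They are
therefore all zero or all non-zero, and so all six coordinates are
non-zero. The covectors $v_{\{1,2,i,j\}}$ are then independent and form
a basis of $N$.

(ii) Let $v \in N \cap N^{(2)}$. For each $i$ the vector
$(v_{ij})_j \in k^4$ is orthogonal to $y, y', y^{(2)}, y'^{(2)}$, where
$y$ and $y'$ are general. These four vectors are independent, as the
example $y = (1,\alpha,0,0)$, $y' = (0,0,1,\alpha)$ with
$\alpha \notin \FF_2$ shows. Hence $v = 0$.

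(iii) Put $y_{ij} = 1 + q_{ij}^{-1}$. We divide $Z_T$ by
$\prod_{e \subset T} q_e$ and expand in the $y_e$. A graph $\Gamma$ on
$T$ with $n$ connected components occurs $2^{n-1}$ times, so
$$ Z_T = \prod_{e \subset T} q_e \cdot
\sum_{\Gamma \text{ connected}} \ \prod_{e \in \Gamma} y_e . $$
On $X$ we have $y_{ij} = c_ic_j/((p_i+r_j)(r_i+p_j))$. In the expansion
in powers of the $c_j$, the terms of lowest degree come from the trees.
They do not cancel, because a star contributes a monomial which no
other tree does. Thus $Z_T \neq 0$. Moreover, when $c$ tends to $0$ in
a general direction, the value of $d\log Z_T$ on the vector
$\sum y_e\,\partial/\partial y_e$ tends to $|T|-1$. For $F_S$ the limit
is $6 + 8 + 3 = 17$, which is odd. Hence $d\log F_S \neq 0$.

Now let $\chi_i = (1 - r_it)/(1 - p_it)$, and for
$\varepsilon \in \{\pm 1\}^T$ write
$\prod_{i \in T} \chi_i^{\varepsilon_i}
= 1 + a_\varepsilon t + b_\varepsilon t^2 + c_\varepsilon t^3 + \cdots$.
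We use the classical fact that the soliton tau function
$$ \sum_{I} \ \prod_{\{i,j\} \subset I} q_{ij}^{-1} \
\prod_{i \in I} \exp\Big( \sum_n (p_i^n - r_i^n)x_n \Big) $$
satisfies Hirota's equation
$(D_1^4 + 3D_2^2 - 4D_1D_3)\,\tau\cdot\tau = 0$ (see \cite{mjd}).
Take the coefficient of the product of the exponentials indexed by $T$
and divide by $24$. We get the identity of rational functions
$$ \sum_{\varepsilon \in \{\pm 1\}^T/\pm} \
\Big( \prod_{i<j,\ \varepsilon_i \neq \varepsilon_j} q_{ij} \Big)
(b_\varepsilon^2 - a_\varepsilon c_\varepsilon) = 0 , $$
which can be reduced modulo $2$. It then has the form \eqref{main},
with $\chi(e_i) = \chi_i$, with $\vt_u^2$ equal to the product in
brackets when $u = \sum_{i \in T} \varepsilon_ie_i$, and with
$\vt_u = 0$ for all other $u$. For these values
$\lambda_{2u}^2 = Z_T$, and $\ell_u\ell_{-u}$ is the sum of the
$a_ia_j$ with $i<j$ and $\varepsilon_i \neq \varepsilon_j$. So Lemma
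\ref{eliminate} gives
$$ \sum_{i<j} (\partial_{ij}\log F_S)\,a_i^2a_j^2 = 0
\qquad \text{for } a_i = p_i + r_i . $$
The substitution $p_i \mapsto (p_i+x)^{-1}$,
$r_i \mapsto (r_i+x)^{-1}$ does not change $q$, and it turns $a_i$ into
$\varphi_i(x)$. Therefore $d\log F_S \in N^{(2)}$. Since this covector
is supported on $S$, we conclude by (i).
\end{proof}

\begin{prop} \label{boundary}
Let $g \geq 5$. Near a general point of $X$, the determinantal scheme
$Y_0 \subset \TT$ on which the covectors $d\log F_S$ have rank at most
$\binom{g-2}{2}$ coincides with $X$.
\end{prop}

\begin{proof}
By Lemma \ref{nodal} we have $X \subset Y_0$, and at our point the
$d\log F_S$ span $N^{(2)}$. It suffices to show that every vector $n$
tangent to $Y_0$ is tangent to $X$. Let $K$ be the annihilator of
$N^{(2)}$, and let $H_S$ be the symmetric bilinear form with matrix
$(\partial_e\partial_{e'}\log F_S)$. Since the rank is exactly
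$\binom{g-2}{2}$, the vector $n$ is tangent to $Y_0$ if and only if
\begin{equation} \label{tangent}
\sum_S d_SH_S(n,\xi) = 0 \quad \text{whenever } \xi \in K
\text{ and } \sum_S d_S\,d\log F_S = 0 .
\end{equation}

We claim that
\begin{equation} \label{hessian}
H_S(n,\xi) = h_S\,v_S(n)\,v_S(\xi) \qquad \text{for } n,\xi \in K .
\end{equation}
In the six variables attached to $S$, the locus \eqref{cross} is a
hypersurface. Let $\rho$ be a local equation of it with
$d\rho = v_S = v$, and put $f_e = \partial_e\log F_S$. By Lemma
\ref{nodal}(iii) we can write
$f_e = h(\partial_e\rho)^2 + \rho\kappa_e$, where $h$ and $\kappa_e$ are
regular and $h$ takes the value $h_S$. Differentiation gives
$H_S(n,\xi) = v(n)\kappa(\xi)$ for $\xi \in K$. By symmetry, the
restriction of $H_S$ to $K$ is a multiple of $v \otimes v$. Since
$\partial_e^2 = \partial_e$, the diagonal entries of $H_S$ are
$f_e + f_e^2$. Thus for $n \in K$
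$$ H_S(n,n) = \sum_e (f_e + f_e^2)n_e^2
= h_S\,v(n)^2 + h_S^2\,v^{(2)}(n)^2 = h_S\,v(n)^2 , $$
and \eqref{hessian} follows.

Suppose that $g = 5$. By Lemma \ref{nodal}(ii), $K$ maps onto the
$3$-dimensional normal space $N^*$. After subtracting a vector tangent
to $X$, we may assume that $n \in K$. The five covectors $d\log F_S$
have a $2$-dimensional space of relations $d$. For each relation
consider the bilinear form
$$ \beta_d = \sum_S d_Sh_S\,v_S \otimes v_S $$
on $N^*$. It is alternating, because
$\beta_d(\xi,\xi) = \sum_S d_Sh_S\,v_S^{(2)}(\xi^{(2)}) = 0$. The
tensors $v_S \otimes v_S$ are independent, since only $v_S \otimes v_S$
has a non-zero entry at a pair of disjoint edges covering $S$. So the
$\beta_d$ form a $2$-dimensional space of alternating forms on a space
of dimension $3$, and their kernels intersect in $0$. By
\eqref{tangent} and \eqref{hessian}, the class of $n$ in $N^*$ lies in
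all these kernels. Hence $n$ is tangent to $X$.

For arbitrary $g$, project to the coordinates attached to five of the
indices. The tangent space of $X$ maps onto the corresponding tangent
space for $g = 5$, and therefore the same holds for $K$. So the
projection of $n$ satisfies \eqref{tangent} for $g = 5$. It follows
that $v_S(n) = 0$ for every $S$, and $n$ is tangent to $X$ by Lemma
\ref{nodal}(i).
\end{proof}

\subsection{Proof of Theorem \ref{weak}}

We may enlarge $k$ and assume that it is complete for a non-trivial
absolute value. Fix general $p_i, r_i$ and let $q^0 \in X$ be the
corresponding point. For $q$ close to $q^0$ and small non-zero
$s_1,\ldots,s_g$, put $\rho_{ij} = q_{ij}^{-1/2}$ and
$$ \omega(m) = \prod_i s_i^{m_i^2} \prod_{i<j} \rho_{ij}^{m_im_j},
\qquad m \in \ZZ^g . $$
Let $A$ be the quotient of $\GG_m^g$ by the lattice with multiplicative
period matrix $\Omega_{ii} = s_i^8$, $\Omega_{ij} = \rho_{ij}^4$. It is
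an ordinary principally polarized abelian variety, with theta function
$\theta(y) = \sum_m \omega(m)^4y^m$. The divisor of $\theta$ is
symmetric, and it misses the origin because $\theta(1) = 1$.

We identify $u \in (\ZZ/4\ZZ)^g$ with the point $\Omega^{u/4}$ of
$G_2$, and put $\Theta_u(y) = \sum_{m \equiv u} \omega(m)y^m$, the
congruence being modulo $4$. Then $\Theta_0 = \theta^4$, and for any
lift of $u$ to $\ZZ^g$ we have
$\Theta_{u+v}(y) = \omega(u)y^u\,\Theta_v(\Omega^{u/4}y)$. Hence
$z_u = \Theta_u/\Theta_0$ and
$$ \vt_u = \sum_{m \equiv u} \omega(m) . $$
Let $T$ be the set of indices $i$ with $u_i$ odd. The quotient of
$\vt_u$ by $\prod_{i \in T} s_i \prod_{e \subset T} \rho_e$ is an
analytic function of $(s,\rho)$ in a neighbourhood of $(0,\rho^0)$. At
$s = 0$ it equals $\prod_{i<j,\ \varepsilon_i \neq \varepsilon_j} q_{ij}$
if $u = \sum_{i \in T} \varepsilon_ie_i$, and it vanishes otherwise.
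The same quotient of $\lambda_{2u}$ therefore specializes to $Z_T(q)$.
By Lemma \ref{nodal}(iii), $A$ lies in $\UU_g$ if the neighbourhood is
small enough.

For the subgroup $W$ generated by the $2e_i$ with $i \in S$, the
quadric \eqref{quadric} extends analytically to $s = 0$, where its
value is
$$ \sum_{i<j} (\partial_{ij}\log F_S)\,a_ia_j . $$
Let $Y'$ be the analytic set on which these quadrics have rank at most
$\binom{g-2}{2}$. By Proposition \ref{boundary}, its intersection with
$s = 0$ has dimension $2g-3$ at $(0,\rho^0)$. After shrinking the
neighbourhood, $Y'$ has dimension at most $3g-3$, and the quadrics have
rank at least $\binom{g-2}{2}$ everywhere.

This neighbourhood contains Jacobians of smooth curves. Indeed, take a
Schottky group whose generators have fixed points $p_i^2, r_i^2$ and
small multipliers. By the product formula of Manin and Drinfeld
\cite{md}, when the multipliers tend to $0$ the diagonal periods of the
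corresponding Mumford curve tend to $0$, and the other periods tend to
the cross-ratios $(q_{ij}^0)^{-2}$. Since the moduli space of curves is
irreducible, this proves (2).

Finally, the periods $\Omega_{ij}$ are local analytic coordinates on
the moduli stack (\cite{fc} chapter III), and
$(s,\rho) \mapsto \Omega$ is finite and bijective. Hence $\YY_g$ has
dimension at most $3g-3$ at such a Jacobian. The Jacobian locus is
irreducible of dimension $3g-3$, and (3) follows. \qed

\section{Some open questions}

\begin{enumerate}
\item Does $\YY_g$ have components other than the Jacobian locus for
$g \geq 5$? If not, Jacobians in $\UU_g$ are characterized by the rank
of a single matrix of theta constants.

\item For $g = 4$ there is only one quadric $Q_W$ and the rank condition
is empty, although Theorem \ref{criterion} applies. Is there a short
expression in the $\vt_u$ for the equation of the Jacobian divisor?

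\item Theorem \ref{criterion} requires $\chi$ to be injective. Which
indecomposable ordinary abelian varieties admit a solution of
\eqref{main} with $a \neq 0$ but not injective?

\item What replaces the constants $\vt_u$, and the equations
\eqref{main}, when the $2$-rank is smaller than $g$?
\end{enumerate}

\end{document}
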